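# Cutoff for conjugation-invariant random walks on symmetric groups, with and without reinforcement

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a step-reinforced random walk on the symmetric group, with an arbitrary conjugation-invariant step distribution, has cutoff. This happens exactly when the time needed to touch every card is concentrated, and reinforcement with parameter $\alpha$ multiplies the cutoff time by $1/(1-\alpha)$. The criterion is new even for ordinary walks. For these we also find the distance to equilibrium for every conjugacy class at every time $t\ge3$, and prove the character bound and cutoff conjectured by Olesker-Taylor, Teyssier and Thévenin. For reinforced random transpositions we find the limit profile.

## 1. Introduction

Let $\mu$ be a probability measure on a finite group and let $\alpha\in[0,1)$. The *step-reinforced random walk* is $S_t=X_1\cdots X_t$. Its first step has law $\mu$. At each time $s\ge2$ we choose $u_s$ uniformly in $[s-1]=\{1,\dots,s-1\}$. With probability $\alpha$ we set $X_s=X_{u_s}$, and otherwise $X_s$ is a fresh sample from $\mu$. For $\alpha=0$ this is the ordinary walk.

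### Previous results

Peres and Qin [PQ] proved cutoff for this walk on the hypercube, and wrote that cutoff on non-abelian groups "may require new ideas and techniques". For conjugation-invariant $\mu$ they showed that reinforcement multiplies a diverging mixing time by at most about $(1+\alpha)/(1-\alpha)$.

On the symmetric group $\mathfrak S_n$, even the case $\alpha=0$ was incomplete. Let $\mu$ be uniform on a class with $f$ fixed points.

- Cutoff was proved for transpositions [DS], for $k$-cycles with $k=o(n)$ [BSZ, H], and for all classes with $n-f=o(n)$ [BS].
- Olesker-Taylor, Teyssier and Thévenin [OTT] proved a sharp character bound and cutoff for $f\ge\delta n$. They conjectured both whenever $f/\sqrt n\to\infty$. Their bound for general $f$ loses a factor 2 in the mixing time.
- The limit profile was found for transpositions [T1], for $k$-cycles with $k=o(n)$ [NO], and for $f\ge\delta n$ and the random involution walk [T2].

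### New results

For a random permutation $Y$ with law $\nu$, put
$$\Delta(Y)=\|\nu-\nu*U_{\mathfrak A_n}\|_{TV},$$
where $U_{\mathfrak A_n}$ is uniform on the alternating group. If the sign of $Y$ is deterministic, this is the usual distance to the uniform law on its coset. In general it differs from the distance to the uniform law on $\mathfrak S_n$ by at most $|\mathbb E\operatorname{sgn}Y|/2$. It is convex in $\nu$, and it does not increase when $Y$ is multiplied by an independent permutation.

The walk has *cutoff at $t_n$* if, for every $\varepsilon\in(0,1)$,
$$\min_{t\le(1-\varepsilon)t_n}\Delta(S_t)\to1,\qquad \sup_{t\ge(1+\varepsilon)t_n}\Delta(S_t)\to0 .$$
Define $\theta(g)\in[0,1]$ by $\max(\operatorname{fix}g,1)=n^{1-\theta(g)}$. Let $\tau$ be the first $t$ such that no point is fixed by all of $X_1,\dots,X_t$.

**Theorem 1.** Fix $\alpha\in[0,1)$. Let $\mu_n$ be any conjugation-invariant probability measures on $\mathfrak S_n$, and let $t_n\to\infty$. The following are equivalent.

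- (a) The walk has cutoff at $t_n$.
- (b) $\tau/t_n\to1$ in probability.
- (c) $(1-\alpha)\,t_n\,\mathbb E_{\mu_n}\theta\to1$ and $t_n\,\mathbb E_{\mu_n}\theta^2\to0$.

In particular, the reinforced walk has cutoff at $t_n$ if and only if the ordinary walk has cutoff at $(1-\alpha)t_n$.

Write $\Phi(\Lambda)=\|\mathrm{Poisson}(1+\Lambda)-\mathrm{Poisson}(1)\|_{TV}$.

**Theorem 2.** Let $\alpha=0$ and let $\mu$ be uniform on a conjugacy class with $f$ fixed points. Then, uniformly over all classes and all $t\ge3$,
$$\Delta(S_t)=\Phi\big(n(f/n)^t\big)+o(1).$$

This fails at $t=2$: a product of two fixed-point-free involutions has an even number of cycles of each length.

**Theorem 3.** Fix $\alpha\in(0,1)$ and $a\in\mathbb R$, and let $\mu$ be uniform on transpositions. At time $t=\lfloor n(\log n+a)/(2(1-\alpha))\rfloor$,
$$\Delta(S_t)\to\Phi(e^{\kappa-a}),\qquad\text{where }\ \kappa=\frac{\log(1/\alpha)}{1-\alpha}-1>0 .$$

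Untouched cards alone would give $\Phi(e^{-a})$. The shift $\kappa$ comes from cards that are moved and then put back by a repeated step.

**Theorem 4.** There is a constant $K$ such that, for all large $n$, every $g\in\mathfrak S_n$ with $f\ge K\sqrt n$ fixed points and every irreducible character $\chi$ satisfy
$$|\chi(g)|\le\chi(1)^{\log f/\log n}.$$
For $g\neq\mathrm{id}$, the ordinary walk generated by the class of $g$ has cutoff at $\log n/\log(n/f)$, in total variation and in $L^2$.

This proves the conjecture of [OTT]. Section 8 separately proves the conjecture of [PQ] on the exponential rate of convergence.

### Method

We group the steps into boundedly many factors, each having between $n^{1/2+\delta}$ and $n^{1-\delta}$ fixed points, and condition on the classes of the factors. In this range a short character inequality (Lemma 5) suffices. All repeated steps go into a single factor, whose fixed points are controlled by a non-crossing constraint.

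Combining the branching rule with the Larsen–Shalev bound is an idea from [OTT], and our grouping is related to the bootstrapping used there. Commuting the unrepeated steps to the end is from [PQ]. The limiting density in Proposition 6 goes back to [T1].

Throughout, $n$ is large, permutations are composed from left to right, and "whp" means with probability tending to 1. Constants $c,C>0$ may depend on fixed parameters but not on $n$.

## 2. A character inequality

For $\lambda\vdash n$, let $\chi_\lambda$ be the irreducible character and $d_\lambda$ its degree. Let $d_{\lambda/\nu}$ count standard skew tableaux, and let $\lambda^*$ be $\lambda$ without its first row.

Transposing $\lambda$ multiplies $\chi_\lambda$ by the sign. So, when bounding $|\chi_\lambda|$, we assume $\lambda_1\ge\lambda_1'$ and call $r=n-\lambda_1$ the *level*. At most $2e^{3\sqrt r}$ partitions have level $r$, transposes included.

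Choosing the entries outside the first row gives
$$\binom{n-r}{r}d_{\lambda^*}\le d_\lambda\le\binom nr d_{\lambda^*},\tag{1}$$
where for the lower bound we put $1,\dots,r$ in the first row. Moreover, for $r\ge1$,
$$\log d_\lambda\ge cr\log(en/r)\ge \frac{cr\log n}{\log(er)}.\tag{2}$$
For $r\le n/3$ the first inequality follows from (1). For $r>n/3$ the diagram has at most $\max(\lambda_1,n/2+1)\le2n/3$ antidiagonals. Filling them successively, each in any order, gives $d_\lambda\ge2^{n/3}$. The second inequality holds because $\log(en/r)\log(er)\ge\log n$.

We use the following known bound. If $n/2\le k\le n$ and $g^*\in\mathfrak S_k$ has no fixed points, then
$$|\chi_\nu(g^*)|\le d_\nu^{1-\gamma}\quad\text{for all }\nu\vdash k,\qquad \gamma=\tfrac12-C_0/\log n .$$
Larsen and Shalev [LS] proved this with $\gamma=\frac12-o(1)$, which is enough for Theorems 1–3. The stated form, with an absolute constant $C_0$, is due to Teyssier and Thévenin [TT].

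If $g$ has $f\le n/2$ fixed points and $k=n-f$, the branching rule therefore gives
$$|\chi_\lambda(g)|\le\sum_{\nu\vdash k}d_{\lambda/\nu}\,d_\nu^{1-\gamma}.\tag{3}$$

**Lemma 5.** If $g$ has $f\le n/2$ fixed points and $0<\beta\le\gamma$, then
$$|\chi_\lambda(g)|\le d_\lambda^{1-\beta}\exp\big(4fn^{\beta-1}r^{1-\beta/2}\big).$$

*Proof.* The right side of (3) is at most the sum of $d_\nu^{1-\beta}$ over all sequences of $f$ successive corner removals from $\lambda$, where $\nu$ is the final shape. Group these sequences by the set $E\subset[f]$ of removals made outside the first row.

A subdiagram of $\lambda$ has at most $\sqrt{2r}$ corners outside its first row, because they lie in rows of distinct lengths. So the group of $E$ contains at most $(2r)^{|E|/2}$ sequences.

Now remove the entries $n,n-1,\dots$ from a uniform standard tableau of shape $\lambda$. A given sequence has probability $d_\nu/d_\lambda$. Suppose the current shape is $\zeta\vdash N$, where $N\ge n/2$. If $\zeta_1>\zeta_2$, the hook formula shows that the next removal is in the first row with probability
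$$\frac1N\prod_{j<\zeta_1}\frac{h_{1j}}{h_{1j}-1}\ge\frac{\zeta_1-\zeta_2}{N}\ge1-\frac{4r}{n}.$$
Here we kept only the factors with $j>\zeta_2$, which telescope. If $\zeta_1=\zeta_2$, the final lower bound is nonpositive and so still valid. Hence the sum of $d_\nu$ over the group of $E$ is at most $d_\lambda(4r/n)^{|E|}$.

Apply Hölder's inequality within each group and sum over $E$:
$$|\chi_\lambda(g)|\le d_\lambda^{1-\beta}\big(1+(2r)^{\beta/2}(4r/n)^{1-\beta}\big)^f .$$
This implies the claim. ∎

## 3. Products of boundedly many classes

**Proposition 6.** Fix $q$. Suppose that, given their conjugacy classes, $Y_1,\dots,Y_q$ are independent and uniform on those classes. Put $f_i=\operatorname{fix}Y_i$ and $Y=Y_1\cdots Y_q$.

1. If whp $f_i\le n^{1-\beta_i}$, for fixed $\beta_i\in(0,\frac12)$ with $\sum\beta_i>1$, then $\Delta(Y)\to0$.
2. If whp $n^{1/2+\delta}\le f_i\le n^{1-\delta}$ for a fixed $\delta>0$, and $n\prod(f_i/n)$ tends in probability to a constant $\Lambda<\infty$, then $\Delta(Y)\to\Phi(\Lambda)$.

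*Proof.* First take deterministic classes, and put $\epsilon=\operatorname{sgn}Y$. The density of $Y$ with respect to the uniform law is $\sum_\lambda a_\lambda\chi_\lambda$, where
$$a_\lambda=d_\lambda\prod_i\frac{\chi_\lambda(Y_i)}{d_\lambda},\qquad a_{\lambda'}=\epsilon a_\lambda .$$

*High levels.* In both cases $f_i\le n^{1-\beta_i}$ for some $\beta_i\in[\delta,\frac12-\delta]$ with $\sum\beta_i\ge1-O(1/\log n)$, where $\delta>0$ is fixed. Apply Lemma 5 with $\beta=\beta_i+x/\log n$ for a large constant $x$. With (2), this gives
$$|a_\lambda|\le d_\lambda^{-1/\log n}e^{Cr^{1-\delta/2}}\le\exp\Big(Cr^{1-\delta/2}-\frac{cr}{\log(er)}\Big).$$
So the sum of $a_\lambda^2$ over levels above $R$ tends to 0 as $R\to\infty$, uniformly in $n$.

*Fixed levels.* In case 1, Lemma 5 gives $|a_\lambda|\le C_rd_\lambda^{1-\sum\beta_i}\to0$ for each $r\ge1$. In this case put $\Lambda=0$.

In case 2 we use [T2, Theorem 2.2]: for fixed $r$ and $f=\operatorname{fix}g\ge\sqrt n$,
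$$\chi_\lambda(g)/d_\lambda=(f/n)^r\big(1+O_r(n/f^2)\big).$$
By (1), in both cases $a_\lambda\to\Lambda^rd_{\lambda^*}/r!$ for each fixed $\lambda^*$.

*The limit.* Let
$$\psi=e^{-\Lambda}(1+\Lambda)^{\operatorname{fix}}=e^{-\Lambda}\sum_j\frac{\Lambda^j}{j!}(\operatorname{fix})_j .$$
The falling factorial $(\operatorname{fix})_j$ is the permutation character on $j$-tuples of distinct points. For any $\lambda$ with $n-\lambda_1=r$, it contains $\chi_\lambda$ with multiplicity $d_{\lambda/(n-j)}\le\binom jrd_{\lambda^*}$, with equality when $j\le n-r$.

Thus $0\le\langle\psi,\chi_\lambda\rangle\le\Lambda^rd_{\lambda^*}/r!$, and this upper bound is the limit for fixed $\lambda^*$. For each $r$, the squares of these bounds sum to at most $\Lambda^{2r}/r!$.

It follows that the density of $Y$ is within $o(1)$ of $(1+\epsilon\operatorname{sgn})\psi$ in $L^2$. For random classes, averaging gives the same conclusion in $L^1$, with $\mathbb E\epsilon$ in place of $\epsilon$. Finally, $\psi$ is bounded in $L^2$, and $\operatorname{fix}$ is asymptotically Poisson(1) on each coset of $\mathfrak A_n$. Hence $\Delta(Y)\to\Phi(\Lambda)$. ∎

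**Lemma 7.** Let $g_1,\dots,g_m$ be independent and uniform on classes with $f_1,\dots,f_m$ fixed points. Put $M=n\prod(f_i/n)$. The number of their common fixed points has mean $M$ and variance at most $M$. If all $f_i\ge1$, then
$$\mathbb E|\operatorname{fix}(g_1\cdots g_m)-M|\le1+\sqrt M.$$

*Proof.* Two given points are both fixed by $g_i$ with probability at most $(f_i/n)^2$, which gives the variance bound. The character $\operatorname{fix}-1$ is irreducible, so
$$\mathbb E\operatorname{fix}(g_1\cdots g_m)=1+(n-1)\prod_i\frac{f_i-1}{n-1}\le1+M.$$
On average, the product therefore has at most one fixed point that is not a common fixed point. ∎

**Proof of Theorem 2.** Take any sequence of classes and times. Pass to a subsequence with $n(f/n)^t\to\Lambda\in[0,\infty]$ and $\theta\to\theta_\infty$. If $\Lambda=\infty$, Lemma 7 gives $\operatorname{fix}S_t\to\infty$ in probability, so $\Delta(S_t)\to1$. Assume $\Lambda<\infty$.

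If $\theta_\infty>1/3$, then $\Lambda=0$, and Proposition 6(1) applies to the first three steps.

If $0<\theta_\infty\le1/3$, we may assume that $t$ is constant or tends to infinity. In the first case Proposition 6(2) applies. In the second, $\Lambda=0$ and Proposition 6(1) applies to a bounded number of steps.

If $\theta_\infty=0$, put $t'=\min(t,\lfloor1.2/\theta\rfloor)$. Then $1-o(1)\le t'\theta\le1.2$ and $n(f/n)^{t'}\to\Lambda$. Split the first $t'$ steps into three blocks whose lengths $m_i$ differ by at most one. By Lemma 7, whp the product of block $i$ has $(1+o(1))\,n(f/n)^{m_i}\in[n^{0.59},n^{0.67}]$ fixed points. Proposition 6(2) gives $\Delta(S_{t'})\to\Phi(\Lambda)$. If $t'<t$ infinitely often, then $\Lambda=0$, and monotonicity finishes the proof. ∎

## 4. Reinforced words

Following Kürsten [Kü] and [PQ], partition $[t]$ into *clusters* $W_j$. Each consists of a fresh time $b_j$ and all times that copy it, directly or indirectly. We call this partition the *word*, and the indices $j$ its *letters*. Then $X_s=g_j$ for $s\in W_j$, where the $g_j$ are i.i.d. with law $\mu$ and independent of the word.

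A letter is *isolated* if $|W_j|=1$ and *repeated* otherwise. Let $I$ and $m$ count the isolated and the repeated letters. We use three facts.

**(W1)** A cluster born at $b$ contains a given later time with probability at most $1/b$, and two given later times with probability at most $2/b^2$. A time $s>b$ belongs to some cluster born by time $b$ with probability at most $C(b/s)^{1-\alpha}$.

Indeed, a union of clusters with $k_s$ elements in $[s]$ gains $s+1$ with probability $\alpha k_s/s$. So $k_s/s$ and $k_s(k_s+1)/(s(s+1))$ are supermartingales, and $\mathbb Ek_s=k_b\prod_{i=b}^{s-1}(1+\alpha/i)$.

**(W2)** The number of clusters in any deterministic family of subsets of $[t]$ differs from its mean by $x$ or more with probability at most $2e^{-x^2/(2t)}$.

Changing the choice made at one time replaces at most two clusters by at most two others. So this is McDiarmid's inequality.

**(W3)** In probability, $I/t\to\frac{1-\alpha}{1+\alpha}$ and $m/t\to\frac{\alpha(1-\alpha)}{1+\alpha}$.

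The first limit is in [PQ, Section 3]. The second follows because $I+m$ is the number of fresh steps.

Let $\sigma$ be the ordered product of the steps with repeated letters. Class measures commute with all point masses. Hence, given the word and the classes of the $g_j$,
$$S_t\ \overset{d}{=}\ \sigma\prod_{j\text{ isolated}}g_j,\tag{4}$$
and these factors are independent and conjugation-invariant.

Call a set $J$ of letters *laminar* if there are times $r_j\in W_j\setminus\{b_j\}$, for $j\in J$, such that the intervals $[b_j,r_j]$ are pairwise nested or disjoint.

**Lemma 8.** Fix a word. Let the $g_j$ be independent and uniform on given classes, with the identity allowed. Put $p_j=1-\operatorname{fix}(g_j)/n$, and suppose that $P=\sum p_j|W_j|\le\log^2n$. Let $J$ contain each $j$ independently with probability $p_j$. Then the product along the word has, on average, at most
$$n\,\mathbb P(J\text{ is laminar})+n^{1/2+o(1)}$$
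fixed points.

*Proof.* Follow a card from a uniform point $x_0$, setting $x_s=g_j(x_{s-1})$ for $s\in W_j$. Each $x_s$ is uniform and independent of all the $g_j$, so the expected number of moves is $P$. Let $J$ be the set of letters that move the card at their first occurrence. It has the stated law, because the trajectory before $b_j$ is independent of $g_j$.

Write $g_j=\pi_j^{-1}\circ c_j\circ\pi_j$. Here $c_j$ is a fixed permutation of $n$ *slots*, and $\pi_j$ is a uniform bijection from points to slots. At time $s\in W_j$, with the card at $x$, explore as follows.

1. Reveal $\pi_j(x)$ if it is unknown. If this newly revealed slot is not fixed by $c_j$, it opens a new *segment*.
2. Reveal the point in slot $c_j(\pi_j(x))$ if it is unknown, and in that case add this slot to the segment containing $\pi_j(x)$.

Put $D=\lceil\sqrt n\rceil$ and $B=\lceil\log^3n\rceil$. Stop and declare *failure* at the first of the four events below. Until then, every revealed value is uniform among at least $n/2$ possibilities.

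- *The card makes its $D$th move.* This has probability at most $P/D$.
- *The $B$th segment opens.* A time in $W_j$ opens a segment with conditional probability at most $2p_j$. So this has probability at most $(2P)^B/B!\le1/n$.
- *A point revealed in step 2 has been visited before.* Each such revelation is a move, so this has probability at most $2DP/n$.
- *A slot revealed in step 1 lies within distance $D$, along a cycle of $c_j$, of the opening slot of an earlier segment of that letter.* Each pair consisting of a visited point and a segment is tested at most once. So this has probability at most $(1+P)B\cdot4D/n$.

Failure thus has probability at most $n^{-1/2+o(1)}$.

Without failure, segments never run into one another, so each move joins two points of one segment. Consider the bipartite graph joining each segment to its points. It grows by adding leaves, so it is a tree. The card walks on this tree, each move passing through a segment of the current letter.

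For $j\in J$, the card crosses a new edge at time $b_j$, away from $x_0$ and into a segment of $j$. If $x_t=x_0$, it first crosses that edge back at some later time $r_j\in W_j$. The intervals $[b_j,r_j]$ are excursions into subtrees, so they are nested or disjoint. Hence $J$ is laminar. ∎

**Lemma 9.** For every $\eta>0$ there is $N_\eta$ with the following property. Whp as $t\to\infty$, the word determines at most $N_\eta$ sets of letters, each of size at most $\eta t$, such that every laminar set lies in one of them.

We call these sets *containers*.

*Proof.* Split $[t]$ into $Q$ consecutive blocks of nearly equal length, where $Q$ is a large constant. For $u\le v$, let $J_{uv}$ be the set of letters born in block $u$ that have another occurrence in block $v$. By (W1) and (W2), whp $|J_{uv}|\le Ct/(\eta Q^2)$ whenever $u>\eta Q/4$, with $C$ absolute.

For laminar $J$, let $\Sigma$ be the set of pairs of blocks containing $(b_j,r_j)$, for $j\in J$. No two of these pairs satisfy $u<u'<v<v'$. So $\Sigma$ is an outerplanar graph with loops, and $|\Sigma|\le3Q$.

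For each such $\Sigma$, take all letters born in the first $\lfloor\eta Q/4\rfloor$ blocks together with $\bigcup_{(u,v)\in\Sigma}J_{uv}$. This set has size at most $\eta t/2+3Ct/(\eta Q)$, which is at most $\eta t$ for large $Q$. There are at most $2^{Q^2}$ choices of $\Sigma$. ∎

## 5. Proof of Theorem 1

Call $\sum_{j\in L}\theta(g_j)$ the *weight* of a set $L$ of letters.

**(c) implies (a) and (b).** Suppose $L$ is determined by the word and $|L|=O(t_n)$. By Chebyshev's inequality, its weight is
$$\frac{|L|}{(1-\alpha)t_n}+o(1)\quad\text{in probability}.\tag{5}$$
Also $\max_{j\in L}\theta(g_j)\to0$ in probability.

At time $\lfloor(1\pm\varepsilon)t_n\rfloor$, the set of all letters has weight $1\pm\varepsilon+o(1)$. By Lemma 7, whp no point is untouched at the later time, and at least $n^{\varepsilon/2}$ points are untouched at the earlier time. This proves (b) and the lower bound in (a).

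For the upper bound, it suffices to show that $\Delta(S_t)\to0$ whenever $t/t_n\to x\in(1,\infty]$.

Suppose first that $x>1+\alpha$. By (W3) and (5), the isolated letters contain three disjoint blocks of weight $\beta+o(1)$, for some $\beta\in(\frac13,\frac12)$. By Lemma 7, whp each block product has $n^{1-\beta+o(1)}$ fixed points. Now use (4) and Proposition 6(1).

Suppose next that $1<x\le1+\alpha$, so that $\alpha>0$. We apply Lemma 8 to $\sigma$, replacing the isolated letters by the identity. Its hypothesis holds whp, since $p_j\le\theta(g_j)\log n$ gives $\mathbb EP=O(\log n)$.

For each container $L$, (W3) and (5) give whp
$$\mathbb P(J\subset L\mid\text{word, classes})=\prod_{j\notin L,\ j\text{ repeated}}(1-p_j)\le n^{-\frac{x\alpha}{1+\alpha}+\frac{x\eta}{1-\alpha}+o(1)}.$$
Take $\eta$ small. Since $x>1$ and $\frac{\alpha}{1+\alpha}<\frac12$, Lemmas 8 and 9 show that whp
$$\operatorname{fix}\sigma\le n^{1-\frac\alpha{1+\alpha}}.$$

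Split the isolated letters into three blocks, each of weight $\frac{x}{3(1+\alpha)}+o(1)$. The exponents of $\sigma$ and of the three blocks lie in $(0,\frac12)$ and sum to $\frac{\alpha+x}{1+\alpha}>1$. Lemma 7, (4) and Proposition 6(1) give $\Delta(S_t)\to0$.

**Each of (a) and (b) implies (c).** We first show that $t_n\mu_n(\theta>\delta)\to0$ for each $\delta\in(0,\frac12)$. Suppose not, and fix an integer $q>1/\delta$. Along a subsequence, with probability bounded below, the word at time $t=\lfloor t_n/2\rfloor$ has $q$ isolated letters with $\theta>\delta$.

Condition on a word and classes for which this happens. Then $\Delta(S_t)=o(1)$ by (4) and Proposition 6(1), and whp $\tau\le t$ by Lemma 7. This contradicts each of (a) and (b).

It follows that $\mathbb E\theta\to0$. Put $t_n'=1/((1-\alpha)\mathbb E\theta)$, and pass to a subsequence with $t_n/t_n'\to x\in[0,\infty]$.

If $x=0$, the letters up to time $2t_n$ have weight $o(1)$. Then $n^{1-o(1)}$ points are untouched at that time, contradicting each of (a) and (b).

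If $x>0$, then $t_n'\mathbb E\theta^2\le\delta/(1-\alpha)+t_n'\mu_n(\theta>\delta)$ for every $\delta$, so (c) holds for $t_n'$. By the first part, (a) and (b) hold for $t_n'$. This forces $x=1$, and hence (c) holds for $t_n$. ∎

## 6. Proof of Theorem 3

Now $g_j$ swaps the ends of a uniform edge $e_j$ of the complete graph. Put $p=2/n$ and $M=n(1-p)^m$. By (W3), $M=n^{1/(1+\alpha)+o(1)}$ whp. Also $n(1-p)^{m+I}\to e^{-a}$ in probability, since $m+I$ has fluctuations of order $\sqrt t=o(n)$.

Split the isolated letters into three nearly equal blocks. By (4), Lemma 7 and Proposition 6(2), it suffices to prove that
$$\operatorname{fix}(\sigma)/M\to e^\kappa\quad\text{in probability}.\tag{6}$$
Steps 1–3 bound this ratio above in expectation. Step 4 bounds it below in probability.

### Step 1. Estimates on the word

Let $V_1,V_2,\dots\subset[t]$ be disjoint, with union $V$. The probability that all of them are clusters is a product over $2\le s\le t$ of the following factors:

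- $1-\alpha$, if $s=\min V_j$ for some $j$;
- $\alpha|V_j\cap[s-1]|/(s-1)$, if $s$ is a later element of $V_j$;
- $1-\alpha|V\cap[s-1]|/(s-1)$, if $s\notin V$.

The factors of the last kind multiply to at most $e^{|V|}\prod_{s\in V}(s/t)^\alpha$. With $\omega(s)=s^{\alpha-1}t^{-\alpha}$, the probability is therefore at most
$$C^{|V|}\prod_j\big[(|V_j|-1)!\,\min V_j\big]\prod_{s\in V}\omega(s).\tag{7}$$
For boundedly many singletons and pairs in $[\varepsilon t,t]$, it is asymptotic to the product of the terms
$$(1-\alpha)(s/t)^\alpha\ \text{ for }\{s\},\qquad\frac{\alpha(1-\alpha)}{s'}\Big(\frac{ss'}{t^2}\Big)^\alpha\ \text{ for }\{s<s'\}.\tag{8}$$

For $A\subset[t]$, let $G(A)$ be the number of repeated letters with exactly one occurrence in $A$, minus the number of repeated letters with all their occurrences in $A$. We claim that, for some $\delta_0>0$,
$$\mathbb EG(A)\ge c|A|\quad\text{if }|A|\le\delta_0t.\tag{9}$$

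For the negative part of $G$, put $u=|A|/t$ and consider a cluster born at $b\in A$. If $b\ge\sqrt u\,t$, it has another element in $A$ with probability at most $\sqrt u$, by (W1). If $b<\sqrt u\,t$, the probability that no time outside $A$ copies $b$ directly is at most $((b+|A|)/t)^\alpha\le(2\sqrt u)^\alpha$. So the negative part has mean at most $2u^{\alpha/2}|A|$.

For the positive part, fix a small $\varepsilon_0>0$ and let $s$ be one of the $\lceil\varepsilon_0|A|\rceil$ largest elements of $A$. Then $s\ge|A|/2$.

- If $s\le t/2$ and $s$ is fresh, it is copied with probability at least $1-2^{-\alpha}$. By (W1), its cluster has a later element in $A$ with probability at most $2\varepsilon_0$.
- If $s>t/2$, then by (8), with probability bounded below, it forms a two-element cluster with a time in $[t/4,t/2]\setminus A$.

So the positive part has mean at least $c|A|$, and (9) follows.

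We also have
$$\mathbb EG(A)=\sum_{s\in A}\big(1-(1-\alpha)(s/t)^\alpha\big)+o(n)\quad\text{if }A\subset[\varepsilon t,t],\ |A|=O(n).\tag{10}$$
Indeed, by (W1), clusters born before $\zeta t$ contain $O(\zeta^{1-\alpha}n)$ times of $A$ on average. For fixed $\zeta$, the other clusters contain $O(n^2/t)=o(n)$ pairs of times of $A$ on average. Letting $\zeta\to0$, we see that $G(A)$ differs in mean by $o(n)$ from the number of non-isolated times in $A$. Now use (8).

Fix a small $\delta\in(0,\delta_0)$. There is $\eta>0$ such that whp the word has the following two properties.

**(P1)** For every $h$ and every union $A$ of $h$ cyclic intervals of $[t]$, we have $G(A)\ge\mathbb EG(A)-hn^{2/3}$.

**(P2)** Suppose a function $[t]\to[n]$ has at most $n^{2/3}$ jumps and takes each value fewer than $(1-\delta/2)t$ times. Then it is nonconstant on at least $3\eta t$ two-element clusters.

Both follow from (W2) and a union bound. In (P1) there are at most $t^{2h}$ sets. In (P2) there are $e^{o(t)}$ functions. Each is nonconstant on at least $c\delta t^2$ pairs in $[\delta t/4,t]$, and by (8) each such pair is a cluster with probability at least $c_\delta/t$.

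Call the word *good* if it satisfies (P1), (P2), the conclusion of Lemma 9 for this $\eta$, and $M\ge n^{1/2+c}$. The word is good whp.

### Step 2. Most fixed cards stay mostly at one point

Fix a good word and follow a card as in Lemma 8. The cards whose exploration fails number $o(M)$ on average. Any other fixed card makes a closed walk on a tree whose edges are distinct letters. In particular, each letter moves it an even number of times.

Suppose that for such a card the function $s\mapsto x_{s-1}$ takes each value fewer than $(1-\delta/2)t$ times. Its set $J$ lies in a container $L$. For fixed $L$, call a time a *trial* if it is either

- the first occurrence of a repeated letter outside $L$, or
- the second occurrence of a two-element cluster outside $L$, whose first occurrence left the card in place at a different point.

At each trial the card moves with conditional probability at least $p$. Our card moves at no trial, and by (P2) it has at least $m+\eta t$ trials. Such cards therefore number at most $nN_\eta(1-p)^{m+\eta t}=o(M)$ on average.

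Each remaining fixed card has a *home* $z$, which it occupies at least $(1-\delta/2)t$ times. Different cards have different homes. Regard time as cyclic and put
$$A=\{s:(x_{s-1},x_s)\ne(z,z)\}.$$
Then $|A|\le\delta t$, and $A$ is a disjoint union of $h\ge0$ cyclic intervals, the *excursions* from $z$. Since the walk is on a tree, each excursion opens and closes with the same letter. Let $H$ be the set of these letters. Their edges contain $z$, so all their occurrences lie in $A$. Call a family of intervals with these properties *admissible*.

A given $z$ is a home with a given admissible family with probability at most
$$p^{|H|}(1-p)^{m+G(A)}.$$
To see this, note that the edges of $H$ must contain $z$, and that the edges of repeated letters with an occurrence outside $A$ must avoid $z$. Condition on these events and run through the excursions, starting each at $z$. A repeated letter with exactly one occurrence in $A$ must not move the card there, by parity. Its edge is independent of the exploration so far, and the card is away from $z$. So this has conditional probability $1-2/(n-1)\le1-p$.

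By (P1), on good words we obtain
$$\mathbb E[\operatorname{fix}\sigma\mid\text{word}]/M\le Z+o(1),\qquad Z=\sum_{\text{admissible}}p^{|H|}(1-p)^{\mathbb EG(A)-hn^{2/3}}.$$

### Step 3. Summing over excursions

We show that $\limsup\mathbb EZ\le e^\kappa+C\delta^{\alpha/2}$, with $C$ independent of $\delta$. By (9), each summand of $Z$ is at most $2^hp^{|H|}e^{-cp|A|}$. We bound the probability of the clusters of $H$ by (7).

Let $s_1<\dots<s_k$ be the occurrences of the letters of $H$. Exactly $h\le k/2$ of them open an excursion. If an excursion wraps from $t$ to $1$, call its letter *exceptional*. That letter first occurs by time $|A|$, so its factor $p\min V_j$ is at most $Ce^{cp|A|/2}$.

Let $N$ be the number of other letters of $H$, and put $R=k-2N$. For each of these letters, *mark* the opening time $s_i$ of its first excursion. Its factor $p\min V_j$ is at most $ps_i$.

*Patterns.* There are at most $3^k$ ways to specify the opening indices and the marked indices. These determine the closing indices.

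*Partitions.* The sum of $\prod(|V_j|-1)!$ over the possible partitions of the indices counts permutations whose cycles are the parts. The two ends of each marked excursion lie in one cycle, and these $N$ cycles are distinct. Inserting the other $R$ indices one at a time shows that the sum is at most $k^R$.

*Times.* If $s_i$ is marked, then $[s_i,s_{i+1}]\subset A$. These intervals are disjoint, so we can distribute the remaining factor $e^{-cp|A|/2}$ among them. Sum over each such $s_{i+1}$ using
$$\sum_{s'>s}ps\,\omega(s')e^{-cp(s'-s)/2}\le Cs\,\omega(s)\le C .$$
This leaves $k-N$ increasing times, each with weight $\omega$. For each of the $k-N-h$ non-opening times, the gap back to the previous remaining time (or to 0) lies in $A$.

Replace each time $s$ by an interval of length $\omega(s)$. The total length is at most $1/\alpha$, and $A$ has length at most $v=\delta^\alpha/\alpha$. Use the $h$ opening positions and the other $k-N-h$ gaps as coordinates. The remaining sum is then at most the volume
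$$\frac{\alpha^{-h}}{h!}\cdot\frac{v^{k-N-h}}{(k-N-h)!}\le\frac{C^kv^{R/2}}{(N+R)!},$$
where we used $k-N-h\ge R/2$ and $v\le1$.

Since $k^R/R!\le e^k$, the terms with given $(N,R)$ contribute at most $C^{2N+R}v^{R/2}/N!$. For small $\delta$, all terms with $R\ge1$ together contribute at most $C\sqrt v$.

If $R=0$, then $H$ consists of $N$ two-element clusters $\{s,s'\}$, and $A$ is the union of the intervals $[s,s']$. Put $x=s/t$ and $y=p(s'-s)$. By (8) and (10), each pair contributes a Riemann sum for
$$\int_0^1\!\!\int_0^\infty\alpha(1-\alpha)x^{2\alpha-1}e^{-y(1-(1-\alpha)x^\alpha)}\,dy\,dx=\int_0^1\frac{(1-\alpha)w}{1-(1-\alpha)w}\,dw=\kappa.\tag{11}$$
Bounds (7) and (9) give the integrable majorant $Cx^{2\alpha-1}e^{-cy}$ for each pair. So these terms contribute at most $\sum_N\kappa^N/N!+o(1)$, as required.

### Step 4. The lower bound

Fix $\varepsilon>0$. Let $\mathcal P$ be the set of two-element clusters with $x\ge\varepsilon$ and $y\le1/\varepsilon$. Consider sets $H\subset\mathcal P$ of size at most $1/\varepsilon$ whose intervals are disjoint. Let $E(z,H)$ be the event that:

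- $H$ is exactly the set of repeated letters whose edges contain $z$;
- the other endpoints $z_j$ of these edges are distinct;
- no repeated letter occurring strictly inside the interval of $j\in H$ has an edge containing $z_j$.

For fixed $z$ these events are disjoint, and each implies $\sigma(z)=z$. Let $Y$ count the points $z$ for which one of them occurs.

A uniform edge avoids $q$ given points with probability $(1-p)^q(1+O_q(n^{-2}))$. Since $t=o(n^2)$,
$$\mathbb P(E(z,H)\mid\text{word})=(1+o(1))(1-p)^m\prod_{j\in H}p(1-p)^{n_j},$$
where $n_j$ counts the repeated letters occurring strictly inside the interval of $j$.

By (8) and (W2), whp $pn_j\le y(1-(1-\alpha)x^\alpha)+o(1)$ for all $j\in\mathcal P$. For the same reason, $p\sum_{\mathcal P}\delta_{(x,y)}$ converges weakly in probability to $\alpha(1-\alpha)x^{2\alpha-1}dx\,dy$ on $[\varepsilon,1]\times[0,1/\varepsilon]$. The intervals have length $o(t)$, so the disjointness requirement has negligible effect. By (11), whp
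$$\mathbb E[Y\mid\text{word}]\ge(e^\kappa-\varepsilon')M,$$
where $\varepsilon'\to0$ as $\varepsilon\to0$.

For the second moment, take $z\ne z'$. When $H\cap H'=\emptyset$ and all the endpoints are distinct, the same computation bounds the probability of $E(z,H)\cap E(z',H')$ by $1+o(1)$ times the product of the probabilities.

Otherwise, either two endpoints coincide or a common letter has edge $\{z,z'\}$. Each possibility costs an extra factor $O(1/n)$, while all other repeated letters still avoid $z$ and $z'$. Since $\sum_Hp^{|H|}=O(1)$, these cases contribute $O(n^{-1}(1-p)^{2m})$ in total.

Thus $\operatorname{Var}(Y\mid\text{word})=o(M^2)$ whp. Letting $\varepsilon\to0$ gives $\operatorname{fix}(\sigma)/M\ge e^\kappa-o(1)$ whp. Steps 2 and 3 give
$$\limsup\mathbb E\big[\operatorname{fix}(\sigma)/M;\ \text{the word is good}\big]\le e^\kappa+C\delta^{\alpha/2}$$
for every small $\delta$. Together these prove (6). ∎

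## 7. Proof of Theorem 4

For each fixed $K$ and large $n$, the bound for $f\ge n/K$ is [OTT, Theorem 1.2]. So assume $K\sqrt n\le f\le n/K$, with $K$ large. Put $k=n-f$, $f=n^{1-\theta}$ and $d=d_\lambda$. Then
$$\frac{\log K}{\log n}\le\theta\le\gamma-\frac1{\log n}.$$
We must show that $|\chi_\lambda(g)|\le d^{1-\theta}$. Level 0 is trivial, and level 1 follows from $\frac{f-1}{n-1}\le n^{-\theta}$.

**Middle levels.** Lemma 5 with $\beta=\theta+1/\log n$, together with (2), proves the bound whenever
$$r^{\theta/2}\ge C\,\frac{\log n}{\log(en/r)}.$$
If $\theta\ge0.01$, this holds for all $r\ge r_0$, where $r_0$ is absolute, because the right side is at most $C\log(er)$. If $\theta<0.01$, it holds for $n^{0.1}\le r\le n^{0.9}$, because then $r^{\theta/2}\ge K^{1/20}$.

**Low levels.** Let $r\ge2$. Suppose that either $\theta\ge0.01$ and $r<r_0$, or $\theta<0.01$ and $r<n^{0.1}$.

By (3), $|\chi_\lambda(g)|/d\le\mathbb Ed_\nu^{-\gamma}$, where $\nu$ is the shape formed by $1,\dots,k$ in a uniform standard tableau of shape $\lambda$. By (1), the probability that $\nu$ has $j$ boxes outside its first row is at most
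$$\binom kj\binom f{r-j}\Big/\binom{n-r}r\le e^{3r^2/n}\binom rj(f/n)^{r-j}.$$
In that case (1) also gives $d_\nu\ge(n/4r)^j$, so $d_\nu^{-\gamma}\le(C\sqrt{r/n})^j$. Summing over $j$,
$$|\chi_\lambda(g)|/d\le(f/n)^r\exp\big(3r^2/n+Cr^{3/2}\sqrt n/f\big).$$
In both cases the argument of the exponential is at most $\theta/3$, for large $K$ and $n$. On the other hand, $d\le n^r/\sqrt{r!}$ gives $d^{-\theta}\ge2^{\theta/2}(f/n)^r$. This proves the bound.

**High levels.** It remains to treat $\theta<0.01$ and $r>n^{0.9}$. Write $\lesssim$ for inequality up to a factor $e^{O(\sqrt n\log n)}$.

Cut $\lambda$ into pieces: the part of each row weakly right of the diagonal, and the part of each column strictly below it. There are at most $2\sqrt n$ nonempty pieces. Let their lengths be $\ell_0=\lambda_1,\ell_1,\dots$, and put $u_i=\ell_i/n$. Then $u_i\le\frac12$ for $i\ge1$.

The virtual degree bound of [TT] states that, for an absolute constant $C$,
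$$\frac{(n-1)!}{\prod_i(\lambda_i-i)!\,(\lambda_i'-i)!}\le d^{1+C/\log n},$$
where the product runs over the diagonal boxes. So the multinomial coefficient satisfies $\binom n\ell\lesssim d^{1+C/\log n}$.

A subdiagram $\nu$ is determined by the numbers $m_i$ of its boxes in the pieces. Also $d_\nu\le\binom km$ and $d_{\lambda/\nu}\le\binom f{\ell-m}$. Hence (3) gives
$$|\chi_\lambda(g)|\le\binom n\ell\ \mathbb E\left[\binom km^{-2/5}\right].$$
Here the $m_i$ are independent $\mathrm{Bin}(\ell_i,k/n)$ variables conditioned to sum to $k$. The conditioning event has probability at least $1/(n+1)$.

By Stirling's formula and $k/n\ge2^{-1/2}$,
$$\binom km^{-1}\lesssim\prod_i(m_i/k)^{m_i}\le\prod_{i\ge1}u_i^{m_i/2}.$$
Therefore
$$|\chi_\lambda(g)|\lesssim\binom n\ell\prod_{i\ge1}\big(n^{-\theta}+u_i^{1/5}\big)^{\ell_i}.$$

For $n^{-3/4}\le u\le\frac12$ and large $K$,
$$\big(n^{-\theta}+u^{1/5}\big)(e/u)^{5\theta/4}\le2K^{-1/16}+0.9\le1 .$$
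Pieces with $u_i<n^{-3/4}$ have total length $O(\sqrt n)$, since the row pieces have distinct lengths and so do the column pieces. Finally, $\binom n\ell\le\prod_{i\ge0}u_i^{-\ell_i}\le\prod_{i\ge1}(e/u_i)^{\ell_i}$. Combining these facts,
$$|\chi_\lambda(g)|\lesssim\binom n\ell^{1-5\theta/4}\lesssim d^{\,1-5\theta/4+C/\log n}\le d^{\,1-\theta-1/\log n}.$$
By (2), the factor $d^{-1/\log n}$ absorbs the error $e^{O(\sqrt n\log n)}$. This proves the character bound.

**Cutoff.** If $t\theta\ge1+\varepsilon$, the squared $L^2$ distance to the uniform law on the coset is at most $\sum_{d_\lambda>1}d_\lambda^{-2\varepsilon}$. This tends to 0 by (2). If $t\theta\le1-\varepsilon$, Lemma 7 gives $\Delta(S_t)\to1$, which also forces the $L^2$ distance to diverge. ∎

## 8. The rate of convergence on a general finite group

Peres and Qin conjectured, after their Proposition 1.3, that the following bound holds with constants independent of $\alpha$. They proved it when $\Gamma\Gamma^{-1}$ generates the group, where $\Gamma=\operatorname{supp}\mu$.

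**Proposition 10.** Suppose the ordinary $\mu$-walk on a finite group $G$ is irreducible and aperiodic. There are $c,C>0$, depending only on $G$ and $\mu$, such that for all $\alpha\in[0,1)$ and all $t$,
$$\|\mathbb P(S_t\in\cdot)-U_G\|_{TV}\le Ce^{-c(1-\alpha)t}.$$

*Proof.* We may assume that $t$ is large. Put $q=|G|$ and $m=\lceil t/2\rceil$. Call $s\in(m,t]$ *free* if $u_s\le m$ and no $s'\le t$ has $u_{s'}=s$. A given block of $q$ consecutive times in $(m,t]$ is free with probability at least $c(q)$. By McDiarmid's inequality, there are at least $ct$ disjoint free blocks except with probability $Ce^{-ct}$.

Condition on $\max(u_s,m)$ for all $s\in(m,t]$, and on all non-free steps. The free steps are then i.i.d. with law
$$\nu=(1-\alpha)\mu+\frac\alpha m\sum_{s\le m}\delta_{X_s}.$$
Some $g\in\Gamma$ has $\nu(g)\ge1/q$. Since $g^q=e$, we get $\nu^{*q}\ge c(1-\alpha)U_B$, where $U_B$ is uniform on
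$$B=\{g^i(xg^{-1})g^{-i}:x\in\Gamma,\ 0\le i<q\}.$$

The subgroup $N$ generated by $B$ is normalized by $g$, and $\Gamma\subset Ng$. Hence $\Gamma^s\subset Ng^s$ for all $s$, and irreducibility and aperiodicity force $N=G$. Since $e\in B$, convolution by $U_B$ has $L^2$ norm less than 1 on functions of mean zero.

Each free block therefore contracts the $L^2$ distance to $U_G$ by a factor $1-c(1-\alpha)$, and no other step increases it. Averaging over the conditioning proves the claim. ∎
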